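# A dichotomy theorem for block-structured integer programming

Claude

*Autonomous unpublished manuscript*

## Abstract

De Loera, Hemmecke, Onn and Weismantel used Graver bases to solve n-fold integer programs in polynomial time. We determine exactly which block structures admit a polynomial algorithm.

Consider any class of matrices that is closed under submatrices and has bounded entries and bounded incidence treedepth. We prove that integer programming over the class is polynomial if its Graver elements have polynomially bounded entries, and NP-hard otherwise.

We also classify all subgraph-closed classes of sparsity patterns, with no depth assumption. For bounded coefficients there are exactly two obstructions to tractability: long paths and large "flowers". Mixed-integer programming has exactly one more, the transposed flower.

## 1. Introduction

We study

$$\min\{f(z):\ b^-\le Az\le b^+,\ \ \ell^-\le z\le \ell^+,\ \ z\text{ integral}\}.\tag{IP}$$

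The matrix $A$ and the linear objective $f$ are integral. The bounds are integers written in binary, or infinite. In the mixed problem (MIP), only a prescribed subset of the variables must be integral.

Throughout, $n$ is the number of rows plus the number of columns of $A$, $\Delta\ge1$ bounds the absolute values of its entries, and $L$ is the input length.

The *incidence graph* $G(A)$ has one vertex for each variable (column) and each constraint (row), and one edge for each nonzero entry. Its *treedepth* is defined recursively. The empty graph has treedepth $0$, a disconnected graph has the maximum treedepth of its components, and a connected graph has treedepth $1+\min_v \operatorname{td}(G-v)$. Thus bounded treedepth describes arbitrary nestings, to bounded depth, of blocks joined by a few linking rows and columns.

The *Graver basis* of a matrix consists of the nonzero integer kernel vectors that are not sums of two such vectors in a common orthant. Let $g(A)$ be the largest absolute entry in the Graver basis of the slack form $[A\mid -I]$.

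### 1.1 Previous results

For bounded entries and block dimensions, polynomial algorithms are known for the following structures.

- n-fold programs [1], two-stage and multistage programs [2, 3], and tree-fold programs [4]. These are unified by fixed-parameter algorithms for primal or dual treedepth [5, 6].
- 4-block programs [7]. Their fixed-parameter tractability was proved in 2026 by Jansen, Ohnesorge and Wambsganz [8] and by Koutecký, Lassota and Ligthart [9]. The latter also treat tree-fold and multistage matrices with a few extra columns.
- Mixed programs of bounded primal or dual treedepth [10]. That paper observes that its method fails for mixed 4-block programs.

On the negative side, Eiben, Ganian, Knop, Ordyniak, Pilipczuk and Wrochna [11] proved NP-hardness for $\Delta=1$ and incidence treedepth five. Briański et al. [12] proved NP-hardness for $\Delta=8$ when each variable occurs in at most two consecutive constraints.

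Each of these results settles a particular structure. To my knowledge, no general classification was known.

### 1.2 The dichotomy for matrices

A *block-structured class* is a class of integer matrices that has bounded entries and bounded incidence treedepth, and is closed under permuting and deleting rows and columns. In (IP), such deletions amount to relaxing a constraint or fixing a variable to zero.

A *rooted matrix* $[u\mid B]$ has a distinguished first column, whose variable $x$ is the *root*. The *bouquet* of several rooted matrices identifies their roots and keeps everything else disjoint. It is therefore a two-stage matrix with the single first-stage variable $x$.

Consider a sequence of rooted 4-block matrices with fixed integer blocks,

$$H(k)=\left(\begin{array}{c|cccc}u_0&B_0&E&\cdots&E\\ u_1&F&P&&\\ \vdots&\vdots&&\ddots&\\ u_1&F&&&P\end{array}\right)\qquad(k\ge1\text{ copies of }P),\tag{1}$$

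where $B_0$ and $P$ are square and $P$ is nonsingular. Put

$$S(k)=B_0-kEP^{-1}F,\qquad w(k)=u_0-kEP^{-1}u_1 .$$

If $\det S(k)\ne0$, then $H(k)$ has a unique kernel vector with $x=1$. It is $(1,y_0(k),y_1(k),\dots,y_1(k))$, where

$$y_0(k)=-S(k)^{-1}w(k),\qquad y_1(k)=-P^{-1}(u_1+Fy_0(k)).\tag{2}$$

We call $H$ a **divider** if $\det S\not\equiv0$ and some coordinate of the rational function $y_0$ is not a polynomial. The basic example is the system $x=z_1+\dots+z_k$, $z_i=v$, which gives $v=x/k$.

**Theorem 1.** *Every block-structured class $\mathcal A$ satisfies exactly one of the following.*

*(a) $g(A)$ is bounded by a polynomial in $n$ on $\mathcal A$, and (IP) over $\mathcal A$ is solvable in polynomial time.*

*(b) For some divider $H$, the class contains every bouquet of matrices $H(k)$. There is $\varepsilon>0$ with $g(A)\ge 2^{n^\varepsilon}$ for infinitely many $A\in\mathcal A$, and feasibility of (IP) over $\mathcal A$ is NP-hard.*

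So, unless P = NP, a polynomial bound on Graver elements is necessary as well as sufficient for tractability of a block-structured class.

### 1.3 The dichotomy for sparsity patterns

A *pattern class* is a class of bipartite graphs, with sides labelled "variables" and "constraints", that is closed under subgraphs.

A **$t$-petal** at a variable $x$ consists of:

- a path, called the *stem*, from $x$ to a constraint $c$;
- $t$ internally disjoint paths of length at least three from $c$ to a variable $v$, meeting the stem only in $c$.

A **$t$-flower** is a union of $t$ such petals that are disjoint apart from their common centre $x$. A **$t$-coflower** is a $t$-flower with the two sides exchanged. A *$t$-path* is a path on $t$ vertices.

**Theorem 2.** *There are computable functions $\Gamma,e$ with the following property. Let $\mathcal G$ be a pattern class. If, for some $t\ge2$, it contains no $t$-path and no $t$-flower, then every $A$ with $G(A)\in\mathcal G$ satisfies $g(A)\le\Gamma(t,\Delta)\,n^{e(t)}$, and (IP) is solvable in time $\Gamma(t,\Delta)\,L^{e(t)}$. Otherwise feasibility of (IP) with $G(A)\in\mathcal G$ is NP-hard, already for $\Delta=3$.*

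**Theorem 3.** *If, for some $t\ge 2$, a pattern class $\mathcal G$ contains no $t$-path, $t$-flower or $t$-coflower, then (MIP) with $G(A)\in\mathcal G$ is solvable in polynomial time for every fixed $\Delta$. Otherwise feasibility is NP-hard, already for $\Delta=3$.*

### 1.4 Consequences

Nested block structures can be described by words over $\{\mathsf C,\mathsf V\}$. Fix a width $k$. A graph has the empty type if each component has at most $k$ vertices. It has type $\mathsf C\omega$ if deleting at most $k$ constraints from each component leaves a graph of type $\omega$. Type $\mathsf V\omega$ is defined in the same way with variables.

Thus n-fold is $\mathsf C$, two-stage is $\mathsf V$, tree-fold is $\mathsf C^a$, and multistage is $\mathsf V^a$. The structures in [9] are $\mathsf{VC}^a$ and $\mathsf V^a$.

**Corollary 4.** *Fix a word $\omega$, a width $k\ge2$, and $\Delta\ge1$.*

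- *(IP) is polynomial if $\omega=\mathsf C^a\mathsf V^b$ or $\omega=\mathsf C^a\mathsf V\mathsf C^b$ with $a,b\ge0$. It is NP-hard for every other word.*
- *(MIP) is polynomial if $\omega$ is $\mathsf C^a$, $\mathsf V^a$, $\mathsf{CV}^a$ or $\mathsf{VC}^a$. It is NP-hard for every other word.*

*In particular, mixed 4-block programs are solvable in polynomial time.*

**Corollary 5.** *For fixed $\Delta$, both (IP) and (MIP) are polynomial at incidence treedepth at most four. Hence the value five in [11] is optimal, unless P = NP.*

A *$t$-spider* consists of $t$ paths of length two that start at a common variable and are otherwise disjoint.

**Corollary 6.** *With the entries of $A$ written in unary, (IP) over a pattern class is polynomial if the class excludes some path and some spider. With entries in binary, it is polynomial if in addition the constraints have bounded degree. In all other cases it is NP-hard.*

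These results classify polynomial-time solvability. They do not classify fixed-parameter tractability, and Section 9 shows that type $\mathsf{CV}$ is already W[1]-hard in the width. The constants are very large, and the proof of Theorem 1 does not compute them. The hardness results use the two-sided rows allowed in (IP).

**Plan.** Section 3 gives an algorithm for matrices with small circuits. Section 4 shows that large circuits require many independent pieces, attached to one variable, that each force a large denominator. Section 5 finds a divider in every such piece. Section 6 shows that every divider encodes 3-SAT, and proves Theorem 1. The remaining sections treat patterns.

## 2. Circuits

We use two standard facts about treedepth. A graph of treedepth $h$ has no $2^h$-path. A graph with no $t$-path has a depth-first search forest of depth less than $t$, and hence treedepth less than $t$.

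A *circuit* of a matrix is a primitive integer kernel vector of minimal nonempty support. Every real kernel vector is a nonnegative combination of circuits in its own orthant, using at most as many circuits as there are columns.

Let $\gamma(A)$ be the largest absolute entry of a circuit of any submatrix of $A$, or $1$ if there is none. Equivalently, we maximize over primitive integer vectors that span the kernel of a submatrix. By deleting columns, we may assume that such a vector has no zero entry.

**Lemma 7.**

1. *$\gamma$ is monotone under submatrices, and $\gamma(A)$ is the maximum of $\gamma$ over the components of $G(A)$.*
2. *If $B$ is a nonsingular submatrix of $A$, the entries of $B^{-1}$ have absolute value at most $\gamma(A)$.*
3. *If $A'$ is $A$ with one row deleted, then $\gamma(A)\le2n\Delta\,\gamma(A')^2$.*
4. *If $A$ has a column, then $\gamma(A)\le g(A)\le n^2\Delta\,\gamma(A)$.*

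*Proof.* Part 1 is immediate.

For part 2, let $z$ be a primitive vector spanning the kernel of $B$ with its $i$th row $B_i$ deleted. The $i$th column of $B^{-1}$ is $z/(B_iz)$, and $B_iz$ is a nonzero integer.

For part 3, let a primitive $z$ span the kernel of a submatrix that contains the deleted row $r$. Without $r$, the kernel has dimension one or two. In the first case $\|z\|_\infty\le\gamma(A')$. In the second case the kernel is spanned by two circuits $z',z''$, and $(rz'')z'-(rz')z''$ is a nonzero integer multiple of $z$.

For part 4, a vector $(z,Az)$ is a circuit of $[A\mid-I]$ exactly when $z$ is a circuit of the submatrix formed by the rows that vanish on $z$. Circuits belong to the Graver basis, which gives the lower bound. Any other Graver element is a combination of at most $n$ circuits in its orthant, with all coefficients less than one. This gives the upper bound. ∎

## 3. The algorithm

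This section combines the proximity argument of Cook, Gerards, Schrijver and Tardos [13] with dynamic programming on the incidence graph, as in [14].

**Lemma 8.** *Let $z^*$ be optimal for the linear relaxation of (MIP). If (MIP) has an optimal solution, then it has one within $\ell_\infty$-distance $n\gamma(A)$ of $z^*$.*

*Proof.* Let $z$ be optimal. Write $(z-z^*,A(z-z^*))=\sum_i\lambda_i(g_i,Ag_i)$ with $\lambda_i\ge0$, using at most $n$ circuits of $[A\mid-I]$ in the same orthant. Put $d=\sum_i\lfloor\lambda_i\rfloor g_i$.

The point $z^*+d$ is feasible for the relaxation, so $f(d)\ge0$. The point $z-d$ is feasible for (MIP), hence optimal. Its distance from $z^*$ is at most $n\gamma(A)$. ∎

Let $Q_\rho=\{a/b: a,b\in\mathbb Z,\ |a|\le\rho,\ 1\le b\le\rho\}$. Given an integer point $z^\circ$, call $z$ *$\rho$-simple* if $Q_\rho$ contains all the numbers

$$z_j-z_j^\circ\qquad\text{and}\qquad\sum_{j\in J}A_{ij}(z_j-z_j^\circ),\tag{3}$$

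for all columns $j$, rows $i$ and sets $J$ of columns.

**Lemma 9.** *Suppose $G(A)$ has no $t$-path. If (MIP) has a $\rho$-simple feasible solution, then in time $(2\rho)^{O(t)}L^{O(1)}$ we can find a feasible solution that is at least as good as every $\rho$-simple one.*

*Proof.* Translate so that $z^\circ=0$, and take a depth-first search forest. Every edge of $G(A)$ joins an ancestor to a descendant.

For each node $v$ we compute a table. An index assigns a number in $Q_\rho$ to every proper ancestor of $v$. For a variable, the number is its value. For a constraint, it is the total contribution of the variables in the subtree of $v$. The table stores the cheapest assignment found to the subtree's variables that matches the index and satisfies all bounds, integrality conditions and constraints in the subtree.

If $v$ is a variable, try each admissible value in $Q_\rho$. Merge the children's tables one at a time, matching the values of ancestors and adding contributions and costs. Discard indices that leave $Q_\rho$. If $v$ is a constraint, check it after the merge, when the contributions of all its variables are known.

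The indices arising from a $\rho$-simple solution are never discarded. Every table has at most $|Q_\rho|^t$ entries. ∎

**Proposition 10.** *Suppose $G(A)$ has no $t$-path and an integer $\bar\gamma\ge\gamma(A)$ is given. Then (IP) is solvable in time $(2n\Delta\bar\gamma)^{O(t)}L^{O(1)}$.*

*Proof.* Solve the linear relaxation. If it is infeasible, so is (IP). If it is unbounded, then (IP) is unbounded exactly when it is feasible [15], so we continue with $f=0$. Given an optimum $z^*$ of the relaxation, apply Lemmas 8 and 9 with $z^\circ=\lfloor z^*\rfloor$ and $\rho=n\Delta(n\bar\gamma+1)$. ∎

## 4. Local denominators control all circuits

A **gadget** is a rooted matrix $[u\mid B]$ with $B$ square and nonsingular. Its *solution* is $y=-B^{-1}u$. Its *denominator* is the least positive integer $q$ for which $qy$ is integral. Given $M\ge1$, a gadget is *$M$-bad* if its denominator does not divide $M$.

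A *gadget at $x$* in $A$ is a submatrix of $A$ that is a gadget with root $x$. Several gadgets at $x$ are *independent* if, after removing $x$, their vertex sets are pairwise disjoint and nonadjacent. Together they then induce their bouquet.

**Proposition 11.** *For every $t\ge2$ there is a computable $e_0(t)$ with the following property. If $G(A)$ has treedepth at most $t$ and no variable has $t$ independent $M$-bad gadgets, then*

$$\gamma(A)\le(2M\Delta n)^{e_0(t)}.$$

*Proof.* The hypothesis passes to submatrices. Keeping $t$ fixed, we use induction on the treedepth $h$ of $G=G(A)$. The case $h=0$ is trivial. By Lemma 7(1) we may assume that $G$ is connected.

*Step 1: a small separator.* For a vertex set $Z$, call a component $K$ of $G-Z$ *wild* if, for some variable $x\in Z$, the set $K\cup\{x\}$ contains an $M$-bad gadget at $x$. This forces $K$ to be adjacent to $x$. Each $x$ accounts for at most $t-1$ wild components, since gadgets in different components are independent.

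Let $Z_1$ consist of one vertex whose deletion lowers the treedepth of $G$. Obtain $Z_{i+1}$ from $Z_i$ by adding, from each wild component, one vertex whose deletion lowers the treedepth of that component. Then $|Z_{i+1}|\le t|Z_i|$.

A component that is not wild is not adjacent to any added vertex, so it remains a component and is still not wild. Hence the wild components of $G-Z_i$ have treedepth at most $h-i$. For $Z=Z_h$ there are none, and $|Z|\le k:=t^t$.

Let $D$ be the submatrix on $G-Z$. Its treedepth is less than $h$, so induction bounds $\gamma(D)$. We also have the following property.

(∗) *If $[u\mid B]$ is a gadget at a variable of $Z$ and $B$ is a submatrix of $D$, then $MB^{-1}u$ is integral.*

Indeed, $B$ is block diagonal along the components of $G-Z$. Each block is square and nonsingular, so it forms a gadget with the root, and none of these gadgets is $M$-bad.

*Step 2: restoring the columns in $Z$.* Let $A^0$ be $A$ without the rows in $Z$. Let $z$ be a primitive vector with no zero entry that spans the kernel of a submatrix $[U\mid D']$ of $A^0$, where $U$ consists of the columns in $Z$. If $U$ has no columns, then $\|z\|_\infty\le\gamma(D)$.

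Otherwise write $z=(\xi,\eta)$ with $\xi\ne0$. The columns of $D'$ are independent, because every kernel vector is a multiple of $z$. Choose rows of $D'$ that form a nonsingular matrix $B$. Let $U_B$ consist of the same rows of $U$, and put $T=-B^{-1}U_B$. Then $\eta=T\xi$.

By (∗), $MT$ is integral. By Lemma 7(2), the entries of $T$ have absolute value at most $n\Delta\gamma(D)$. So both $MT$ and $Q=M(U+D'T)$ are integer matrices with entries bounded by

$$\beta=2Mn^2\Delta^2\gamma(D).$$

We have $Q\xi'=0$ exactly when $(\xi',T\xi')$ is in the kernel of $[U\mid D']$. Thus $\xi$ spans $\ker Q$. Since $Q$ has at most $k$ columns, Cramer's rule gives a nonzero integer vector $\xi'\in\ker Q$ with entries at most $(k\beta)^{k-1}$. The vector $(M\xi',MT\xi')$ is a nonzero integer multiple of $z$. Therefore $\gamma(A^0)\le(k\beta)^k$.

*Step 3: restoring the rows in $Z$.* Apply Lemma 7(3) at most $k$ times. This bounds $\gamma(A)$ by a power of $2M\Delta n$ whose exponent depends only on $t$ and $h$. ∎

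## 5. Large denominators come from dividers

A *rooted submatrix* is a submatrix that retains the root.

**Lemma 12.** *For all $h,\Delta,\tau$ there is a computable $M=M(h,\Delta,\tau)$ with the following property. Every $M$-bad gadget with treedepth at most $h$ and entries bounded by $\Delta$ has a rooted submatrix $H(N)$, where $H$ is a divider and $N\ge\tau$. Moreover, the block $P$ of $H$ has a connected graph, and every $H(k)$ has treedepth at most $2h+1$.*

*Proof.* Put $N=\max\{\tau,(h+1)^2+1\}$. All matrices in this proof have entries bounded by $\Delta$. We begin with a pigeonhole argument that is standard for treedepth (compare [16]).

*Claim.* For all $j,a$ there is a number $s(j,a)$ with the following property. Suppose that $|Z_0|\le a$, and that $G-Z_0$ has treedepth at most $j$ and more than $s(j,a)$ vertices. Then we can add at most $j$ vertices to $Z_0$ to obtain a set $Z$ such that $N$ components of $G-Z$ are identical, including their entries towards $Z$.

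For $j=0$ take $s=0$. Let $j>0$. If some component $K$ has more than $s(j-1,a+1)+1$ vertices, add to $Z_0$ a vertex that lowers the treedepth of $K$, and apply induction inside $Z_0\cup K$. Otherwise all components have bounded size, so there are boundedly many possibilities for a component together with its entries towards $Z_0$. If $s(j,a)$ is large enough, one possibility occurs $N$ times. This proves the claim.

Let $M$ be the least common multiple of the denominators of the finitely many gadgets with at most $s(h,1)$ vertices besides the root.

Given an $M$-bad gadget, take a smallest rooted submatrix $[u\mid B]$ that is an $M$-bad gadget. It has more than $s(h,1)$ vertices besides the root $x$. Apply the claim with $Z_0=\{x\}$. This puts $[u\mid B]$ in the form (1) with $k=N$, where the copies of $P$ are the identical components. The block $E$ has at most $h$ nonzero rows, and $F$ has at most $h$ nonzero columns. Deleting $Z$ shows that every $H(k)$ has treedepth at most $2h+1$.

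If $P$ had a nonzero kernel vector, its $N$ copies would span an $N$-dimensional space on which $B$ has rank at most $h<N$. This is impossible because $B$ is nonsingular. The same argument applies to the transposes. Hence $P$ is square and nonsingular, $B_0$ is square, and $\det S(N)\ne0$.

At most $h$ rows of $[w(k)\mid S(k)]$ depend on $k$, so all its minors have degree at most $h$. In particular $\det S$ has at most $h$ roots. Among $1,\dots,(h+1)^2$ there are therefore $h+1$ consecutive integers $k$ with $\det S(k)\ne0$. For these $k$, the matrix $H(k)$ is a gadget smaller than $H(N)$. By minimality, $My_0(k)$ and $My_1(k)$ are integral.

Suppose $y_0$ were polynomial. By Cramer's rule and (2), both $y_0$ and $y_1$ would then be polynomial of degree at most $h$. By Newton interpolation, a polynomial of degree at most $h$ that is integral at $h+1$ consecutive integers is integral at every integer. So $My_0(N)$ and $My_1(N)$ would be integral, although $H(N)$ is $M$-bad. Hence $H$ is a divider. ∎

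## 6. Every divider is hard

The final Chinese-remainder encoding below goes back to Stockmeyer and Meyer [17], and was used in [11] for essentially the basic divider. Our task is to obtain the required incongruences from an arbitrary divider.

**Proposition 13.** *Let $H$ be a divider, and let $\mathcal B$ consist of all submatrices of bouquets of matrices $H(k)$. Then feasibility of (IP) over $\mathcal B$ is NP-hard. Also, there is $\varepsilon>0$ such that $\gamma(A)\ge2^{n^\varepsilon}$ for infinitely many $A\in\mathcal B$.*

*Proof.* Among all dividers obtained from $H$ by deleting rows and columns that pass through $B_0$, choose one with $B_0$ smallest. Call it $H$ again. Its block $B_0$ is nonempty.

*Step 1: relaxing one row removes the large denominators.* Expand $\det S(k)$ along the first row. Some cofactor is not identically zero. Delete the first row and the corresponding column. By minimality the resulting sequence is not a divider, so its solution (2) is polynomial in $k$. The equations it satisfies are polynomial identities, so they hold for all $k$.

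Set the deleted variable to zero and clear the denominators of these polynomials. We obtain a constant $\mu\ge1$ with the following property.

(†) *For every $k$, some integer vector with root value $\mu$ makes all rows of $H(k)$ vanish, except possibly the first.*

*Step 2: excluding one residue.* Fix $k$ with $\det S(k)\ne0$, and let $q=q(k)$ be the denominator of $H(k)$. Since (2) consists of fixed rational functions, $q(k)$ is polynomially bounded in $k$.

Let $\Lambda\subseteq\mathbb Z^2$ consist of the pairs $(x,\sigma)$ for which some integer vector with root value $x$ gives $\sigma$ in the first row and zero in all other rows. Since $H(k)$ is a gadget, $\Lambda$ is a lattice of rank two, and

$$\Lambda\cap(\mathbb Z\times\{0\})=q\mathbb Z\times\{0\}.$$

So $\Lambda$ has a basis $(q,0),(\xi,\eta)$ with $\eta>0$. Such a basis can be computed in time polynomial in $k$ using the Hermite normal form [15]. By (†), the number $d=\gcd(q,\xi)$ divides $\mu$.

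Leave all variables unbounded, restrict the first row to $[\eta,(q/d-1)\eta]$, and set the other rows to zero. The feasible root values are those with $x\equiv j\xi\pmod q$ for some $1\le j<q/d$. These are exactly the multiples of $d$ that are not multiples of $q$.

Adding $a$ times the root column to the row bounds translates this set by $a$. So, for each multiple $a$ of $d$, one copy of $H(k)$ expresses

$$d\mid x\quad\text{and}\quad x\not\equiv a\pmod q.$$

Now let $m>1$ divide $q$ and be coprime to $\mu$, and let $r$ be a residue modulo $m$. Use one copy for each $a\in[0,q)$ with $d\mid a$ and $a\equiv r\pmod m$. There is at least one such $a$, and there are at most $q$. The bouquet of these copies expresses exactly

$$d\mid x\quad\text{and}\quad x\not\equiv r\pmod m.\tag{4}$$

*Step 3: finding moduli.* Some coordinate of $y_0$ equals $R/Q$, where $R,Q\in\mathbb Z[k]$ are coprime over $\mathbb Q$ and $Q$ is nonconstant. Note that $Q$ divides $\det S$ over $\mathbb Q$. Choose $\alpha,\beta\in\mathbb Z[k]$ and an integer $\nu\ne0$ with $\alpha R+\beta Q=\nu$.

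By Chebotarev's density theorem, the primes modulo which $Q$ has a root have positive density among all primes. Given $N$, exhaustive search therefore finds, in time polynomial in $N$, distinct primes $p_1,\dots,p_N\le (2N)^{O(1)}$ that do not divide $\mu\nu$, together with roots $k_i$ of $Q$ modulo $p_i$.

Suppose $k\equiv k_i\pmod{p_i}$ and $\det S(k)\ne0$. Then $p_i$ divides $Q(k)\neq 0$ but not $R(k)$, so $p_i\mid q(k)$.

Let $m$ be a product of one, two or three distinct primes $p_i$. The Chinese remainder theorem gives a positive $k=O(m)$ that satisfies the relevant congruences and avoids the finitely many roots of $\det S$. Then $m\mid q(k)$, and (4) has a representation of size polynomial in $N$.

*Step 4: the reduction.* Take a 3-SAT formula on $N$ variables in which no clause repeats a variable. Use (4) to exclude all residues modulo $p_i$ other than $0$ and $1$. We read $x\bmod p_i$ as the $i$th truth value. For each clause, use (4) to exclude its falsifying residue modulo the product of its primes.

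A feasible $x$ gives a satisfying assignment. Conversely, given a satisfying assignment, choose $x$ with the corresponding residues and with $\mu\mid x$. This satisfies every condition (4), because each $d$ divides $\mu$. So feasibility is NP-hard.

Finally, take a bouquet of $N$ gadgets $H(k)$ of size polynomial in $N$, with the $i$th denominator divisible by $p_i$. Its kernel is one-dimensional, and the root entry of the primitive kernel vector is a nonzero multiple of $p_1\cdots p_N\ge2^N$. This gives the bound on $\gamma$. ∎

We also need a labelled form of a theorem of Ding [18].

**Lemma 14.** *Rooted matrices with bounded entries and bounded treedepth are well-quasi-ordered by the rooted submatrix relation. In particular, every set of them has finitely many minimal elements, up to permutation.*

*Proof.* Arrange the vertices in a tree of bounded height, with the root variable on top, so that every edge of the incidence graph joins an ancestor to a descendant. Label each node with its side and with its entries towards its ancestors. There are finitely many labels.

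By Higman's lemma and induction on the height, these trees are well-quasi-ordered by injections that preserve the root, the labels and the parent relation. Each such injection exhibits a rooted submatrix. ∎

**Proof of Theorem 1.** Let $h$ and $\Delta$ bound the treedepth and the entries in $\mathcal A$. Call a rooted matrix *repeatable* if the bouquet of any number of its copies lies in $\mathcal A$.

Suppose that some divider has every $H(k)$ repeatable. Since $H(k)$ is a rooted submatrix of $H(k+1)$, all bouquets of these matrices lie in $\mathcal A$. Proposition 13 and Lemma 7(4) then give (b).

Suppose that no such divider exists. Consider the non-repeatable rooted matrices with entries bounded by $\Delta$ and treedepth at most $2h+1$. By Lemma 14 they have finitely many minimal elements $W_1,\dots,W_r$. Choose $m$ such that, for every $i$, the bouquet of $m$ copies of $W_i$ is not in $\mathcal A$. Let $\tau$ bound the number of vertices of every $W_i$, and put $M=M(h,\Delta,\tau)$.

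We claim that every $M$-bad gadget in a matrix of $\mathcal A$ contains some $W_i$ as a rooted submatrix. By Lemma 12, it contains $H(N)$ for a divider $H$ and some $N\ge\tau$. Some $H(k)$ is not repeatable, so it contains some $W_i$. This copy of $W_i$ meets at most $\tau$ copies of $P$, so $W_i$ also occurs in $H(N)$. This proves the claim.

Put $t=\max\{2,h,rm\}$. Among $t$ independent $M$-bad gadgets at one variable, $m$ would contain the same $W_i$, contrary to the choice of $m$. So Proposition 11 bounds $\gamma$ by a polynomial on $\mathcal A$. Lemma 7(4) and Proposition 10 give (a).

The two cases exclude each other by the growth of $g$. ∎

## 7. Sparsity patterns

### 7.1 Dividers contain petals

**Lemma 15.** *If $H$ is a divider whose block $P$ has a connected graph, then $G(H(t+1))$ contains a $t$-petal at the root $x$.*

*Proof.* Let $\partial$ be the set of vertices outside the copies of $P$ that have a neighbour in them. Each vertex of $\partial$ has a neighbour in every copy.

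Since $y_0$ is not polynomial, $S(k)$ is not constant. So $E$ and $F$ are nonzero, and $\partial$ contains a constraint and a variable other than $x$. There is also a path from $x$ to $\partial$, possibly of length zero. Otherwise the solution, which is supported on the component of $x$, would not depend on $k$.

*Case 1: for some variable $v\in\partial\setminus\{x\}$, there is a path from $x$ to $\partial\setminus\{v\}$ that avoids $v$.*

A shortest such path meets $\partial$ only at its end and avoids the copies of $P$. If it ends in a variable, extend it through one copy to a constraint of $\partial$. We now have a stem from $x$ to a constraint $c\in\partial$ that avoids $v$. Each of $t$ unused copies supplies a path of length at least three from $c$ to $v$. This gives a $t$-petal.

*Case 2: there is no such $v$.*

A shortest path from $x$ to $\partial$ must then end in every variable of $\partial\setminus\{x\}$. So there is exactly one such variable $v$, and $x\notin\partial$. Moreover, $v$ separates $x$ from the rest of $\partial$. All copies of $P$ lie in one component $K$ of the graph with $v$ deleted, and $x\notin K$.

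Split the rows of $B_0$ into those outside and those inside $K$. Split $y_0$ into the coordinates $y'$ outside $K\cup\{v\}$, the coordinate $y_v$, and the coordinates $y''$ inside $K$. The system $w(k)+S(k)y_0=0$ becomes

$$u'+B'y'+a\,y_v=0,\qquad b(k)\,y_v+B''y''=0.$$

Only $b(k)$ depends on $k$, and it does so affinely.

The matrix $S(k)$ is nonsingular over $\mathbb Q(k)$, so $B'$ and $B''$ have independent columns. Counting rows shows that one of them is square and the other has one extra row.

- If $B'$ has the extra row, then $[B'\mid a]$ is square and nonsingular, so $y_v$ is constant.
- If $B''$ has the extra row, then $[b(k)\mid B'']$ is square and nonsingular, so $y_v=0$.

In either case, applying constant left inverses of $B'$ and $B''$ shows that $y'$ and $y''$ are polynomial. This contradicts the assumption that $H$ is a divider. ∎

### 7.2 Paths are hard

**Proposition 16.** *Feasibility of (IP) is NP-hard when $G(A)$ is a path and $\Delta=3$.*

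*Proof.* We build a chain of integer variables, with the first fixed to zero. Consecutive variables $y,y'$ are linked by one constraint of one of three kinds:

- a *choice*, $0\le y'-y\le1$;
- a *rounding*, $\delta-1\le2y'-3y\le\delta$ with $\delta\in\{0,1\}$, which says $y'=\varphi_\delta(y):=\lfloor(3y+\delta)/2\rfloor$;
- a *halving*, $y-2y'=\beta$ with $\beta\in\{0,1\}$.

*Claim.* For every integer $s\ge1$, one can compute in polynomial time a composition $\Phi$ of $O(\log s)$ roundings with $\Phi(1)-\Phi(0)=s$.

For $s=1$ take the identity. For $s\ge2$, let $d$ be the integer nearest to $2s/3$. Then $1\le d\le5s/6$ and $s\in\{\lfloor3d/2\rfloor,\lceil3d/2\rceil\}$. By induction, some composition maps $0,1$ to $a,a+d$. The difference $\varphi_\delta(a+d)-\varphi_\delta(a)$ is $\lfloor3d/2\rfloor$ if $3a+\delta$ is even, and $\lceil3d/2\rceil$ otherwise. A suitable $\delta$ proves the claim.

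We have $\varphi_\delta(2y+z)=3y+\varphi_\delta(z)$. So if $\Phi$ has $\lambda$ steps, then $\Phi(2^\lambda y+\epsilon)=3^\lambda y+\Phi(\epsilon)$. Precede $\Phi$ by $\lambda$ doublings $y'-2y=0$ and then one choice. The resulting segment of the chain realizes exactly the transitions

$$y\longmapsto3^\lambda y+\Phi(0)+s\epsilon,\qquad\epsilon\in\{0,1\}.\tag{5}$$

Take a Subset Sum instance with positive integers $a_1,\dots,a_N$ and target $T\geq 0$. Let $W$ be least with $2^W>T+\sum_i a_i$. We construct $N$ segments (5), from last to first. Once $\lambda_{i+1},\dots,\lambda_N$ are known, choose $s_i\in[1,2^W]$ with

$$3^{\lambda_{i+1}+\dots+\lambda_N}s_i\equiv a_i\pmod{2^W},$$

and apply the claim to $s_i$.

Concatenate the segments in the order $1,\dots,N$. The final value is congruent modulo $2^W$ to $C+\sum_i a_i\epsilon_i$, where $C$ is the final value when all $\epsilon_i$ are zero. Append $W$ halvings that prescribe the last $W$ binary digits of $C+T$.

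The chain has $O(NW)$ variables. It is feasible exactly when $\sum_i a_i\epsilon_i\equiv T\pmod{2^W}$ has a $0/1$ solution. By the choice of $W$, this congruence is an equality. ∎

Adding slack variables gives hard programs in equality form whose incidence graph is a tree of maximum degree three. This strengthens the hardness theorem of [12]. It also shows that the parameterization by largest coefficient and feedback vertex number, raised in [11], is intractable.

### 7.3 Proof of Theorem 2

Suppose $G(A)$ contains no $t$-path and no $t$-flower. Its treedepth is less than $t$. Put $M=M(t,\Delta,t+1)$. By Lemmas 12 and 15, every $M$-bad gadget contains a $t$-petal at its root. So $t$ independent ones would give a $t$-flower. Proposition 11 yields

$$\gamma(A)\le\bigl(2\,M(t,\Delta,t+1)\,\Delta\,n\bigr)^{e_0(t)}.\tag{6}$$

Lemma 7(4) and Proposition 10 give the positive statement.

If $\mathcal G$ contains arbitrarily long paths, apply Proposition 16.

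In the remaining case, $\mathcal G$ has no $s$-path for some $s$, but has arbitrarily large flowers. Call a flower *$(a,b)$-regular* if all stems have length $a$ and all its other defining paths have length $b$. By the pigeonhole principle, an $s^2m$-flower in $\mathcal G$ contains an $(a,b)$-regular $m$-flower with $a,b<s$. One pair $(a,b)$ occurs for infinitely many $m$, so $\mathcal G$ contains all $(a,b)$-regular flowers.

Take a petal with these lengths and $k$ paths from $c$ to $v$. Let each constraint other than $c$ equate its two variables. Let $c$ equate its stem neighbour with the sum of its other neighbours. This defines a sequence (1) with entries in $\{0,\pm1\}$, in which $P$ is the interior of one path. Its solution has $v=1/k$, so it is a divider. The graphs of all its bouquets lie in $\mathcal G$, and Proposition 13 applies. ∎

## 8. Mixed programs: proof of Theorem 3

**The algorithm.** The difficulty is that the common denominator of an optimal solution can be superpolynomial. We show that each individual number in (3) nevertheless has a small denominator.

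Let $\bar\gamma$ be the bound (6). Treat the relaxation as in Proposition 10, and put $z^\circ=\lfloor z^*\rfloor$. By Lemma 8 we may add the integer bounds $\|z-z^\circ\|_\infty\le n\bar\gamma+1$.

Take an optimal solution, fix its integer variables, and choose the continuous variables at an optimal vertex. Then a subvector of the solution equals $B^{-1}\tilde b$, where $B$ is a nonsingular submatrix of $A$ and $\tilde b$ is integral. All other coordinates are integers.

Each number in (3) therefore differs by an integer from some $\psi B^{-1}\tilde b$. Here $\psi$ is zero, a unit row vector, or a row $i$ of $A$ restricted to the columns of $B$ and with some entries replaced by zero. The denominator of this number divides the denominator of the gadget

$$A_\psi=[\psi^{\mathsf T}\mid B^{\mathsf T}],$$

and so is at most $\gamma(A_\psi)$.

After exchanging sides, $G(A_\psi)$ is $G(B)$ with one new constraint $\psi$. This graph has no $2t$-path, since deleting $\psi$ would leave a $t$-path. Suppose it had a $2t$-coflower.

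- If $\psi$ is not the centre, discard the petal containing it, if any.
- If $\psi$ is the centre, it has degree at least two, so it comes from a row $i$. Discard the petal containing $i$, if any, and replace $\psi$ by $i$.

Either way $G(A)$ contains a $t$-coflower, a contradiction.

So (6), with $2t$ in place of $t$, bounds every $\gamma(A_\psi)$ by one number $\gamma^*$ that is polynomial in $n$. Our optimal solution is $\rho$-simple for $\rho=n\Delta(n\bar\gamma+1)\gamma^*$, and Lemma 9 solves the problem.

**Hardness.** If $\mathcal G$ has arbitrarily long paths or arbitrarily large flowers, use Theorem 2. Otherwise the pigeonhole argument of Section 7.3 shows that $\mathcal G$ contains all $(a,b)$-regular coflowers for some fixed $a,b$.

In a petal of a coflower, the stem runs from the central constraint to a variable $v$, and many paths join $v$ to a constraint $c$. Keep $q$ of these paths. From one further path, keep only the variable $w$ adjacent to $c$. Let $c$ equate $w$ with the sum of its other $q$ neighbours. Let every other constraint of the petal, apart from the centre, equate its two variables. Require only $w$ to be integral.

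The variable adjacent to the centre then equals $w/q$. So, with entries in $\{0,\pm1\}$, we can express any equation

$$\sum_j w_j/q_j=0,\tag{7}$$

where the $q_j$ are given in unary and the integers $w_j$ lie in prescribed intervals.

We reduce Exact Cover by 3-Sets to (7), in the spirit of Wojtczak's hardness results for rational Subset Sum [19]. Let $\mathcal S$ be a family of 3-subsets of $\{1,\dots,N\}$. Choose distinct primes $p_1,\dots,p_N>N+|\mathcal S|$ of polynomial magnitude, and put $p_S=\prod_{i\in S}p_i$.

For each $S\in\mathcal S$, choose a positive integer $m_S\le Np_S$ that is divisible by none of $p_1,\dots,p_N$ and satisfies

$$m_S\,p_S/p_i\equiv1\pmod{p_i}\qquad(i\in S).$$

This is possible: the congruences fix a unit class modulo $p_S$, and each of the other $N-3$ primes divides at most one of its first $N$ positive members.

Consider the following instance of (7), in which the last sum uses variables fixed to $-1$:

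$$\sum_S\frac{\epsilon_S}{m_Sp_S}+\sum_S\frac{w_S}{m_S}-\sum_i\frac1{p_i}=0,\qquad\epsilon_S\in\{0,1\},\ w_S\in\mathbb Z.$$

Let $m$ be the least common multiple of the $m_S$. The middle sum ranges over $\frac1m\mathbb Z$. The remaining terms add up to a number $r$ whose denominator divides $mp_1\cdots p_N$. So suitable $w_S$ exist exactly when no $p_i$ divides the denominator of $r$. Now

$$p_i\,r\equiv\sum_{S\ni i}\epsilon_S-1\pmod{p_i}.$$

Since $p_i>|\mathcal S|$, the condition says that every element is covered exactly once. ∎

## 9. Proofs of the corollaries

**Corollary 4.** The graphs of type $\omega$ and width $k$ form a pattern class of treedepth at most $k(|\omega|+1)$. So the class excludes a path.

Suppose that a $t$-flower with $t>(a+b+1)k$ has type $\mathsf C^a\mathsf V^b$ or $\mathsf C^a\mathsf V\mathsf C^b$. After the first $a$ rounds of deletion, the component of the centre still contains at least $t-ak$ intact petals.

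For the first word, this leaves a constraint of degree greater than $t$. But in a graph of type $\mathsf V^b$, constraints have degree at most $(b+1)k$.

For the second word, the next round deletes at most $k$ variables of this component. So in some petal the variable $v$ survives with degree $t$. But in a graph of type $\mathsf C^b$, variables have degree at most $(b+1)k$.

Hence both kinds of word exclude large flowers, and Theorem 2 gives a polynomial algorithm.

Every other word has $\mathsf{VVC}$ or $\mathsf{VCV}$ as a subsequence. A $(1,3)$-regular flower has both of these types: delete $x$, and then delete $v$ and $c$ from each petal in either order. Only isolated edges remain. Section 7.3 gives hardness with $\Delta=1$.

For (MIP), the same analysis with the sides exchanged shows that large coflowers occur exactly when $\omega$ has $\mathsf{CCV}$ or $\mathsf{CVC}$ as a subsequence. The words avoiding all four subsequences are those listed. Apply Theorem 3, noting that its coflower reduction also has $\Delta=1$. ∎

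**Corollary 5.** A 2-flower or 2-coflower is connected and contains two disjoint cycles of length at least six. Each such cycle has treedepth at least four, and one of them survives the deletion of any vertex. So these graphs have treedepth at least five, as does the 16-path. Apply Theorem 3. ∎

**Corollary 6.** For hardness, paths are covered by Proposition 16. A spider leg expresses $x\not\equiv r\pmod m$ as $r+1\le x-mv\le r+m-1$, so Step 4 of Proposition 13 gives hardness with unary entries. A single constraint of unbounded degree with binary entries expresses Subset Sum.

Now suppose that $G(A)$ has no $t$-path and no $t$-spider, where $t\ge3$.

For unary entries, replace each term $av$ of a constraint by plus or minus the sum of $|a|$ new variables, each equated to $v$ by a new constraint. The new matrix has $\Delta=1$. Each edge has become a bundle of paths of length three, so there is no $(3t+2)$-path. In a $t$-flower of the new graph, the centre and the variables $v$ of the petals have degree at least three, so they are original vertices. Each petal would therefore supply one leg of a $t$-spider in $G(A)$. Hence there is no $t$-flower, and Theorem 2 applies.

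For binary entries, suppose also that constraints have degree at most $t$. Take a maximal spider at a variable $x$. Any other variable that shares a constraint with $x$ lies in this spider or is adjacent to one of its constraints. So there are at most $t^2+t$ such variables. Since path lengths are bounded, every component has boundedly many variables, and Lenstra's algorithm [20] applies to each. ∎

**The exponent must depend on the class, unless FPT = W[1].** Bin Packing with unary item sizes $s_i$ is W[1]-hard in the number $k$ of bins [21]. Use $0/1$ variables $x_{ij}$ with $\sum_{j=1}^kx_{ij}=1$. Make $s_i$ copies of $x_{ij}$, each tied to it by an equation, and bound the sum of all copies belonging to bin $j$ by the capacity. This program has $\Delta=1$, type $\mathsf{CV}$ and width $\max\{k,2\}$. So type $\mathsf{CV}$, which is polynomial for every fixed width, is W[1]-hard in the width.
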